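\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\ra}{\rightarrow}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\Z}{\boldsymbol{Z}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}

\title[A complex six-sphere without hypersurfaces]{A complex structure on the six-sphere without hypersurfaces or foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complex structure on $S^6$ which has no compact complex hypersurface and whose tangent sheaf has no subsheaf of rank one or two. In particular it has no holomorphic vector field and no holomorphic foliation. It is a small deformation of a complex six-sphere of algebraic dimension zero with a $\C^*$-action and a single hypersurface. A resonance along this hypersurface yields a deformation which destroys both.
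\end{abstract}

\maketitle

\section{Statement of results}

The purpose of this paper is to prove the following theorem.

\begin{Theorem}\label{main}
There exists a compact complex threefold, diffeomorphic to the sphere $S^6$, such that
\begin{enumerate}
\item it contains no compact complex hypersurface, and
\item its tangent sheaf has no coherent subsheaf of rank one or two.
\end{enumerate}
\end{Theorem}

Property (1) is a strong form of the vanishing of the algebraic dimension. Property (2) rules out continuous symmetries and fibrations, even infinitesimally.

\begin{Corollary}\label{cor}
Such a threefold has algebraic dimension $0$ and Kodaira dimension $-\infty$. It carries no nonzero holomorphic vector field, and no holomorphic foliation or distribution of dimension one or two, singular or not. Its tangent bundle is stable, and hence Hermite--Einstein, with respect to every Gauduchon metric.
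\end{Corollary}

The first complex structures on $S^6$ were found by Alp\"oge and Claude \cite{ac}; see also Engel \cite{en}. These, like the later ones in \cite{lr,v1,v2}, are fibered in complex tori over the projective line and have algebraic dimension one. Viaclovsky \cite{v3} has recently obtained examples of algebraic dimension zero from an automorphism of a K3 surface. Each of them contains a Hopf surface and admits a $\C^*$-action. To our knowledge no example with either of the properties (1) and (2) was known. Hypersurfaces and the stability of the tangent bundle on complex six-spheres of algebraic dimension zero are studied by Peternell \cite{pe}.

Our threefold is the general fiber of a family, and we prove the theorem in the following more precise form.

\begin{Proposition}\label{fam}
There is a holomorphic family $f:{\mathcal X}\ra T$ of compact complex threefolds $X_t$ diffeomorphic to $S^6$, over a disc $T$ with center $0$, with the following properties. The fiber $X_0$ admits a nontrivial $\C^*$-action and contains exactly one irreducible hypersurface, which is a Hopf surface $H$. Every fiber $X_t$, $t\neq0$, has the properties {\rm (1)} and {\rm (2)} of Theorem \ref{main}.
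\end{Proposition}

The construction of $X_0$ follows the plan of \cite{v3}. An automorphism of a K3 surface due to McMullen \cite{mc} gives a threefold $Y$ with a $\C^*$-action, by a gluing of Kato's type \cite{ka}. An elliptic curve $E\subset Y$ is then replaced by a Hopf surface $H$, a surgery which goes back to Tsuji \cite{ts}. The threefold $Y$, and the fact that such a surgery yields $S^6$, are due to Viaclovsky.

In \cite{v3} the contraction defining $H$ is taken strong in comparison with the expansion in the direction normal to $H$. We need a weak contraction, tuned so that a resonance occurs. This is possible when $E$ lies over a saddle point of the automorphism. We find such a point in Section 2 and construct $X_0$ in Section 3. In Section 4 we show that the resonance gives an infinitesimal deformation of weight one for the $\C^*$-action, and that there are no obstructions of higher weight. In Section 5 we prove that the resulting deformation has the stated properties.

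\vspace{3mm}
{\em Remark 1.1}. In a non-K\"ahler family it is not enough to show that the hypersurfaces of $X_0$ do not deform. Fujiki and Pontecorvo \cite{fp} showed that a half Inoue surface, which has algebraic dimension zero, is a limit of elliptic surfaces. The line bundles defining the elliptic fibrations do not extend to their central fiber. We exclude this phenomenon by showing that every line bundle on $X_t$ extends to a line bundle on ${\mathcal X}$ which is invariant under a circle action.

\section{Preliminaries}

We write $\Theta$ for the holomorphic tangent sheaf, and $S^1=\R/\Z$. The {\em flow} $\vp_s$ and the {\em trajectories} of a holomorphic vector field $\xi$ are always taken in real time $s$.

Suppose that $\xi$ generates an action of $S^1$ on a complex manifold $V$, and let $F$ be $\OO$ or $\Theta$. An $F$-valued form $\omega$ has {\em weight} $j$ if $\vp_s^*\omega=e^{2\pi ijs}\omega$. For a holomorphic section this means that the Lie derivative $L_\xi\omega$ equals $2\pi ij\omega$. Let $A_j(V)$ be the weight $j$ part of the Dolbeault complex of $F$, and let $H^q(V,F)_j$ be its cohomology. If $V$ is compact, $H^q(V,F)$ is the direct sum of these spaces. Every orbit has arbitrarily small invariant Stein neighborhoods. Hence, by averaging,
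\begin{equation}\label{orb}
H^q(V,F)_j=H^q(V/S^1,F_j),
\end{equation}
where $F_j$ is the sheaf on the orbit space of holomorphic sections of weight $j$.

We quote the following result of McMullen \cite{mc}; it is his realization of the Salem number $\lambda_{18}$.

\begin{Theorem}\label{mcm}
There is a complex projective K3 surface $S$ with an automorphism $g$ whose characteristic polynomial on $H^2(S,\Z)$ is the product of the cyclotomic polynomial $x^4-x^2+1$ and the Salem polynomial
\[
x^{18}-x^{17}+x^{16}-x^{15}-x^{12}+x^{11}-x^{10}+x^9-x^8+x^7-x^6-x^3+x^2-x+1 .
\]
\end{Theorem}

Since $S$ is projective, $g$ has finite order on the transcendental lattice. So the first factor belongs to that lattice and the second to ${\rm Pic}\,S$, which has rank $18$. At $x=1$ the factors take the values $1$ and $-1$. Thus $1-g^*$ is bijective both on $H^2(S,\Z)$ and on ${\rm Pic}\,S$. No curve in $S$ is periodic under $g$, because no root of a Salem polynomial is a root of unity.

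The automorphism $g$ multiplies the holomorphic $2$-form by a primitive $12$th root of unity $\delta$. Conjugating $(S,g)$ by an automorphism of the field $\C$ does not change the characteristic polynomial, as one sees from \'etale cohomology. We may therefore assume that
\[ \delta=e^{\pi i/6}. \]

\begin{Lemma}\label{saddle}
There is a fixed point $p$ of $g$ at which the eigenvalues of $dg$ satisfy $|\lambda_1|<1<|\lambda_2|$ and $\lambda_1\lambda_2=\delta$. There is a smooth rational curve $C\subset S$ with $p\notin C$.
\end{Lemma}

{\em Proof}. For $k=1,2,4$ the trace of $g^k$ is $1,-1,3$ on ${\rm Pic}\,S$ and $0,2,-2$ on the transcendental lattice. So each of $g,g^2,g^4$ has three fixed points, counted with multiplicity. Multiplicities do not decrease under iteration. Hence these three maps have the same fixed points with the same multiplicities. In particular $-1$ and $\pm i$ are not eigenvalues of $dg$ at a fixed point.

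To a fixed point we attach the number $z={\rm tr}(dg)/(1+\delta)$. Let $z_1,z_2,z_3$ be these numbers, repeated according to multiplicity. Since $\det dg=\delta$, the number $z$ is real if both eigenvalues have modulus one. For the first assertion it therefore suffices to show that some $z_l$ is not real.

Put $\rho=\sqrt3$ and $\kappa=2-\rho$. By the holomorphic Lefschetz formula \cite{to}, the local indices $\nu_k$ of $g^k$ have sum $1+\delta^{-k}$. At a simple fixed point $\nu_k=1/\det(1-dg^k)$, that is,
\begin{gather*}
(1+\delta)\nu_1=\frac1{1-z},\qquad (1+\delta)^2\nu_2=\frac1{1-z^2},\\
(1+\delta)^4\nu_4=\frac1{(1-z^2)(z^2-\kappa^2)} .
\end{gather*}
Consequently
\begin{align*}
2(1+\delta)^2\nu_2-(1+\delta)\nu_1&=1/(1+z),\\
(1-\kappa^2)(1+\delta)^4\nu_4-(1+\delta)^2\nu_2&=1/(z^2-\kappa^2).
\end{align*}
At a fixed point of multiplicity $m>1$ we have $z=1$, and the last two identities hold with their right sides multiplied by $m$. To see this, take coordinates in which the $2$-form has constant coefficient, and compose $g$ with a small general translation. The point splits into $m$ simple fixed points with determinant $\delta$. They account for all the nearby fixed points of the second and fourth iterates. The indices are Grothendieck residues, so their local sums depend continuously on the translation.

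Summing over the fixed points, we obtain
\begin{equation}\label{lef}
\sum\frac1{1+z_l}=4+3\rho,\qquad \sum\frac1{z_l^2-\kappa^2}=3+2\rho .
\end{equation}
Write $Q(z)=\prod(z-z_l)=z^3+az^2+bz+c$. The first equation says that $Q'(-1)=-(4+3\rho)Q(-1)$. We also have $Q'(1)=(2+\rho)Q(1)$. This is the Lefschetz formula for $g$ if the fixed points are simple, and otherwise both sides vanish. These two linear equations give
\[ b=(3\rho-5)a+2\rho-4,\qquad c=(6\rho-11)a+3\rho-5 . \]
Put $R(w)=\prod(w-z_l^2)=w(w+b)^2-(aw+c)^2$. The second equation in (\ref{lef}) becomes
\[ 0=R'(\kappa^2)+(3+2\rho)R(\kappa^2)=\kappa(40\rho-72)\,a(a-1). \]
The discriminant of $Q$ is $-22\kappa^3$ if $a=0$, and $2785-1608\rho$ if $a=1$. Both are negative, since $2785^2=7756225<7756992=3\cdot1608^2$. So $Q$ has a non-real root.

For the second assertion it is enough to find two disjoint smooth rational curves. The discriminant group of ${\rm Pic}\,S$ has at most four generators. By \cite[Cor.~1.13.5]{ni}, ${\rm Pic}\,S$ has the negative definite lattice $E_8$ as an orthogonal summand. Take a class of positive square orthogonal to this summand. After a change of sign and reflections in $(-2)$-classes it becomes nef. The curves orthogonal to it then form an ADE configuration with at least eight components, and two of these are disjoint. \hfill $\square$

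\section{The central fiber}

We fix $S,g,p,C$ as above and first recall the threefold $Y$ of \cite[\S2]{v3}.

There is a line bundle $M$ on $S$ with $g^*M\cong M\otimes\OO(C)$. A homomorphism $M\ra g^*M$ with divisor $C$ defines a fiberwise linear map $\Phi_1:M\ra M$ over $g$. We normalize it to be the identity on the fiber $M_p$, and put $\Phi=u\Phi_1$ for $u\in\C^*$. Let $\beta:\hat M\ra M$ be the blowing-up of the curve $g(C)$ in the zero section. Then $\Phi=\beta\circ\sigma$ for an open embedding $\sigma:M\ra\hat M$.

Let $B\subset M$ be the open unit disc bundle of a Hermitian metric, and let $M^\times$ be the complement of the zero section. If $|u|$ is small, then $\Phi(\bar B)\subset B$. The compact manifold
\[ K=\beta^{-1}(\bar B)-\sigma(B) \]
has the outer boundary $\pa B$ and the inner boundary $\sigma(\pa B)$. Identifying them by $\sigma$, we obtain a compact complex threefold $Y$.

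The fibers of $K\ra S$ are annuli, except over $g(C)$, where they consist of two discs meeting at a point. These points form a curve $D\cong C$. Multiplication by $e^{2\pi is}$ on $M$ induces an action of $S^1$ on $Y$; we denote its generator by $\xi$. The action is free outside $D$. Near $D$ there are coordinates $(y_0,y_+,y_-)$ of weights $(0,1,-1)$ in which the projection to $S$ is $(y_0,y_+y_-)$, and $y_+$ is a fiber coordinate of $M$. Hence $K/S^1$ is homeomorphic to $S\times[0,1]$, and $Y/S^1$ is the mapping torus of $g$. The annulus over $p$ closes up to an elliptic curve $E\cong\C^*/u^{\Z}$ in $Y$.

We now choose $u$. Let $\ell_1$ be a logarithm of $\lambda_1$. Then $\ell_2=\pi i/6-\ell_1$ is a logarithm of $\lambda_2$. For an integer $n\geq12$ put
\[ \tau=\frac{n\ell_1}{2\pi i}-\frac{11}{12},\qquad u=e^{2\pi i\tau}=\delta\lambda_1^n . \]
We fix $n$ so large that $|u|$ is small enough for the above construction and for Lemma \ref{cohY} below. Set
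\[ (\mu_1,\mu_2,\mu_3)=(-\ell_1,-\ell_2,2\pi i)/\tau . \]
Then
\begin{equation}\label{mu}
\mu_1+\mu_2=-\tfrac1{12}\mu_3,\qquad n\mu_1+\tfrac{11}{12}\mu_3=-2\pi i .
\end{equation}
Since ${\rm Im}\,\tau>0$ and $n\geq 12$, it follows that
\[ {\rm Re}\,\mu_1<0,\qquad {\rm Re}\,\mu_2<0,\qquad {\rm Re}\,\mu_3>0. \]
Moreover $\mu_1$ and $\mu_3$ are linearly independent over $\R$, because $|\lambda_1|\neq1$.

Let $x_1,x_2,x_3$ be coordinates on $\C^3$, and write $\pa_l=\pa/\pa x_l$. By {\em the plane} and {\em the axis} we mean $\{x_3=0\}$ and $\{x_1=x_2=0\}$. For a polydisc $P=\{|x_1|,|x_2|,|x_3|<\ve\}$ we put
\[ P_E=P-\{x_3=0\},\qquad P_H=P-\{x_1=x_2=0\},\qquad P_*=P_E\cap P_H . \]

\begin{Lemma}\label{real}
There is a germ at $0\in\C^3$ of a holomorphic vector field, again denoted by $\xi$, with the following properties. It has the linear part $\sum\mu_lx_l\pa_l$ and is tangent to the plane and to the axis. For small $\ve$ there is a local biholomorphism $\iota:P_E\ra Y$ which carries $\xi$ to $\xi$ and the punctured axis into $E$. This map identifies the space of trajectories in $P_E$ with an open neighborhood of $E/S^1$ in $Y/S^1$.
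\end{Lemma}

{\em Proof}. We construct a model which is correct to a high order $N$, and remove the error by the Newlander--Nirenberg theorem. For similar uses of that theorem see \cite{py} and \cite{v3}.

Take coordinates $z=(z_1,z_2)$ at $p$, and write the fiber coordinate of $M^\times$ as $e^{2\pi is}$, $s\in\C$. Then $\xi=\pa_s$, and $\Phi$ lifts to a map $\gamma(z,s)=(g(z),s+\tau+O(z))$ commuting with translations in $s$. We have $\lambda_1^a\lambda_2^b=1$ if and only if $a=b\in12\Z$. Put $h=(z_1z_2)^{12}$ and $\Lambda={\rm diag}(\lambda_1,\lambda_2)$. By the Poincar\'e--Dulac normal form we can change $z$, and add a function of $z$ to $s$, so that up to terms of order $N$ in $z$
\[ \gamma(z,s)=\bigl(\lambda_1z_1(1+a_1(h)),\ \lambda_2z_2(1+a_2(h)),\ s+\tau+a_3(h)\bigr). \]
Here the $a_l$ are polynomials vanishing at $0$. Solving order by order, we find polynomials $b_l$ vanishing at $0$ such that $\gamma=\gamma_0+O(|z|^N)$, where
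\[ \gamma_0=\Lambda\circ\exp W,\qquad W=b_1(h)z_1\pa_{z_1}+b_2(h)z_2\pa_{z_2}+(\tau+b_3(h))\pa_s . \]
The field $W$ is invariant under $\Lambda$ and commutes with $\pa_s$.

On $\C^3$ put $h=(x_1x_2)^{12}x_3$, and define near $0$
\[ \xi_0=\frac{2\pi i\,x_3\pa_3-(\ell_1+b_1(h))x_1\pa_1-(\ell_2+b_2(h))x_2\pa_2}{\tau+b_3(h)} . \]
On the universal covering of $\{x_3\neq0\}$ we use the coordinates $(v_1,v_2,\theta)$ given by $x_3=e^{2\pi i\theta}$ and $v_l=e^{\ell_l\theta}x_l$. The deck transformation is $(v,\theta)\mapsto(\Lambda v,\theta+1)$. We have $h=(v_1v_2)^{12}$ and
\[ \xi_0=(\tau+b_3(h))^{-1}\bigl(\pa_\theta-b_1(h)v_1\pa_{v_1}-b_2(h)v_2\pa_{v_2}\bigr). \]
The map $G(v,\theta)=\exp(\theta W)(v,0)$ is defined and locally biholomorphic near $v=0$. It carries $\xi_0$ to $\pa_s$ and the deck transformation to $\gamma_0$, and $G(0,\theta)=(0,\tau\theta)$.

Let $r=e^{2\pi i\theta_0}>0$ be small and let $r'>0$ be much smaller. Consider the real hypersurface $\Sigma=\{|x_1|,|x_2|<r',\ |x_3|=r\}$, cut open so that $\theta\in\theta_0+[0,1]$. Near the end $\theta=\theta_0+1$ replace $G$ by $\gamma\gamma_0^{-1}G$, interpolating with a cut-off function of $\theta$. This changes $G$ by $O(|v|^N)$, and the images of the two ends are now related by $\gamma$. We thus get a smooth map $\psi:\Sigma\ra Y$. For small $r'$ the map $(a,s)\mapsto\vp_s\psi(a)$ is a diffeomorphism of $\Sigma\times S^1$ onto a neighborhood of $E$. Indeed, it is a diffeomorphism onto $E$ for $v=0$, and its differential is invertible there.

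Let $P'=\{|x_1|,|x_2|<r',\ |x_3|<r\}$. Along the flow of $\xi_0$ in $P'$, $|x_3|$ increases exponentially and $|x_1|,|x_2|$ decay at least like $e^{-cs}$. By taking $r$ small we arrange that $c>0$, as well as a bound for the first derivatives of $\xi_0$, depends only on the $\mu_l$ and not on $N$. A point $a\in P'$ off the plane reaches $\Sigma$ at a time $s(a)$, which tends to infinity uniformly as $x_3\ra0$. We extend $\psi$ to these points so that it commutes with the flows.

Let $J$ be the pull-back by $\psi$ of the complex structure of $Y$, and let $J_0$ be the standard one. Both are invariant under the flow. Near $\Sigma$ the difference $J-J_0$ vanishes to order $N-1$ along the axis. By Gronwall's inequality, the derivatives of order at most $9$ of the flow and of its inverse grow at most exponentially in time, with an exponent independent of $N$. Hence the derivatives of order at most $8$ of $J-J_0$ at $a$ are
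\[ O\bigl(e^{(c'-c(N-9))s(a)}\bigr), \]
where $c'$ is independent of $N$. Choose $N$ with $c(N-9)>c'$. Then $J$ extends to $P'$ as an almost complex structure of class $C^8$, equal to $J_0$ along the plane and the axis. Its Nijenhuis tensor vanishes by continuity. By \cite{nn}, $(P',J)$ is a complex manifold.

The flow of $\xi_0$ preserves $J$, so it is the flow of a $J$-holomorphic vector field $\xi$ with the same linear part. The plane and the axis are invariant $J$-complex submanifolds. Take $J$-holomorphic coordinates at $0$ which are tangent to the $x_l$ and in which these submanifolds keep their equations. A trajectory in $P'$ meets a sufficiently small polydisc $P$ of the new coordinates in a connected set. So $\iota=\psi|P_E$ has the required properties. \hfill $\square$

\vspace{3mm}
For small $\ve$ the function $\max(|x_1|,|x_2|)$ decreases and $|x_3|$ increases along the trajectories of $\xi$ in $P$. Every trajectory in $P_E$ leaves through the face $|x_3|=\ve$, and every trajectory in $P_H$ enters through the face $\max(|x_1|,|x_2|)=\ve$. So the space of trajectories in $P_E$ is the product of a $4$-ball and a circle, and that in $P_H$ is the product of a $3$-sphere and a disc.

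For $V=P_E,P_H,P_*$ we form the quotient of $V\times S^1$ by the relation $(\vp_r(a),s)\sim(a,s+r)$, and call it $N_E,N_H,N_*$ respectively. It is a circle bundle over the space of trajectories. It has a unique invariant complex structure for which the map $\iota:a\mapsto(a,0)$ is locally biholomorphic. By Lemma \ref{real}, $N_E$ is a neighborhood of $E$ in $Y$ and $N_*=N_E-E$. On the other hand $H=N_H-N_*$ is the quotient of a punctured neighborhood of $0$ in the plane by the contraction $\vp_1$. Thus $H$ is a Hopf surface. We put
\[ U=Y-E,\qquad X=U\cup_{N_*}N_H . \]
A trajectory in $P_*$ enters close to the plane if and only if it leaves close to the axis. Hence $X$ is Hausdorff and compact. It is a complex threefold with $X-H=U$, and it does not change when $\ve$ is decreased. The field $\xi$ extends to $X$ and has no zero on $H$. It generates an action of $S^1$, and hence of $\C^*$.

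\begin{Lemma}\label{sphere}
$X$ is diffeomorphic to $S^6$.
\end{Lemma}

{\em Proof} (cf.\ \cite[\S6]{v3}). The surface $S$ is simply connected and $1-g_*$ is bijective on $H_2(S,\Z)$. So the mapping torus $Y/S^1$ has $H_2=0$, and its fundamental group is $\Z$, generated by the circle $E/S^1$. This circle has codimension four, so $U/S^1$ has the same $\pi_1$ and $H_2$.

The closed topological $5$-manifold $Z=X/S^1$ is the union of $U/S^1$ and the $3$-sphere $H/S^1$. Along a meridian of this sphere $x_3$ winds once around $0$, so the meridian generates $\pi_1(U/S^1)$. Hence $Z$ is simply connected, and the homology sequence of the pair $(Z,U/S^1)$ gives $H_2(Z)=0$. By Poincar\'e duality $Z$ is a homology sphere.

The $2$-sphere $D$ has codimension three in $Z$. Therefore $Z-D$ is simply connected, and by Alexander duality the inclusion of a small $2$-sphere linking $D$ is a homotopy equivalence. Over this sphere the circle bundle $X-D\ra Z-D$ is the Hopf fibration. So the inclusion into $X-D$ of a small $3$-sphere linking $D$ is a homotopy equivalence. In particular $X$ is simply connected. The group $H_k(X,X-D)$ is $\Z$ for $k=4,6$ and zero otherwise, and $H_4(X,X-D)\ra H_3(X-D)$ is bijective. Thus $X$ is a homotopy $6$-sphere. It is diffeomorphic to $S^6$ by the $h$-cobordism theorem and \cite{km}. \hfill $\square$

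\section{Cohomology of the central fiber}

We begin with two lemmas on $Y$.

\begin{Lemma}\label{cohY}
For all sufficiently small $|u|$ the following hold.
\begin{enumerate}
\item $H^q(Y,\Theta)_j=0$ for all $q$ and all $j\geq1$.
\item $H^q(Y,\OO)=0$ for $q\geq2$. The space $H^1(Y,\OO)$ has dimension one and weight zero. It is spanned by the image of the class in $H^1(Y,\Z)$ dual to $\pa B$.
\end{enumerate}
\end{Lemma}

{\em Proof}. Let $F$ be $\OO$ or $\Theta$. Let ${\mathcal F}_j$ and ${\mathcal G}_j$ be the sheaves on $S$ of sections of $F$ of weight $j$ along the fibers of $M^\times$ and of $K$ respectively. Then ${\mathcal F}_j=M^{-j}$ for $F=\OO$. For $F=\Theta$ we have ${\mathcal F}_j={\mathcal A}\otimes M^{-j}$, where ${\mathcal A}$ is the bundle of invariant vector fields on $M^\times$.

On each fiber of $K/S^1=S\times[0,1]\ra S$ the sheaf $F_j$ is locally constant outside at most one point, so it has no higher cohomology there. By (\ref{orb}) and the Mayer--Vietoris sequence of the gluing we get an exact sequence
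\[ \cdots\ra H^q(Y,F)_j\ra H^q(S,{\mathcal G}_j)\xrightarrow{\,r_+-r_-\,}H^q(S,{\mathcal F}_j)\ra\cdots . \]
Here $r_+$ is the restriction to the outer boundary, and $r_-$ is the restriction to the inner boundary followed by $\sigma^*$.

Let $j\geq1$. Then $r_+:{\mathcal G}_j\ra{\mathcal F}_j$ is an isomorphism. This is clear outside $g(C)$. Along $g(C)$ both sheaves are freely generated by $y_+^j$ if $F=\OO$, and by
\[ y_+^j\,\pa/\pa y_0,\qquad y_+^{j+1}\,\pa/\pa y_+,\qquad y_+^{j-1}\,\pa/\pa y_- \]
if $F=\Theta$. The map $r_-r_+^{-1}$ is the pull-back $\Phi^*=u^j\Phi_1^*$. It is a bundle map over $g$, equal to the tensor product of the one for $j=1$ and a $(j-1)$st power of a map of line bundles. So its norm on $L^2$ forms with values in ${\mathcal F}_j$ is at most $(c|u|)^j$, with $c$ independent of $j$ and $u$. The same bound holds on Dolbeault cohomology with the quotient norm. If $c|u|<1$, then $r_+-r_-$ is bijective and $H^q(Y,F)_j=0$. For $F=\OO$ and $j\leq-1$ the same argument applies with $r_+$ and $r_-$ interchanged, the generator being $y_-^{|j|}$.

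For $F=\OO$ and $j=0$ the map is $1-g^*$ on $H^q(S,\OO)$. It is zero for $q=0$ and equals $1-\bar\delta\neq0$ for $q=2$, while $H^1(S,\OO)=0$. Thus $H^1(Y,\OO)$ is spanned by the coboundary of the constant $1$, and (2) follows. \hfill $\square$

\vspace{3mm}
For $\chi\in\C^*$ let $I_\chi$ be the flat line bundle on $Y$ obtained from the trivial bundle on $K$ by gluing with the factor $\chi$. By (2) these bundles form the image of $H^1(Y,\OO)$ in ${\rm Pic}\,Y$.

\begin{Lemma}\label{sec}
We have $H^0(Y,\Omega^1\otimes I_\chi)=0$. The spaces $H^0(Y,I_\chi)$ and $H^0(Y,\Theta\otimes I_\chi)$ vanish unless $\chi=1$, and then they are spanned by $1$ and $\xi$ respectively.
\end{Lemma}

{\em Proof}. It suffices to consider a section of some weight $j$. It gives a function, vector field or $1$-form $\omega$ of weight $j$ on $M^\times$ with $\Phi^*\omega=\chi\omega$.

Let $V$ be one of $\OO_S,\Theta_S,\Omega^1_S$, and let $v$ be a nonzero section of $V\otimes M^{-j}$ with $\Phi^*v=\chi v$. The divisorial part $\Delta$ of its zero scheme satisfies $g^*\Delta+jC=\Delta$. Comparing the sums of the coefficients, as in \cite[\S3]{v3}, we get $j=0$. Since $S$ is a K3 surface, it follows that $V=\OO_S$, that $v$ is constant, and that $\chi=1$.

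This settles the case of functions. If $\omega$ is a vector field, its image in $\Theta_S\otimes M^{-j}$ must vanish. So $\omega$ is a multiple of $\xi$ by a function, to which the first case applies. If $\omega$ is a $1$-form, the function $\omega(\xi)$ is constant. If it were nonzero, then $j=0$ and a multiple of $\omega$ would be a holomorphic connection on $M$. This is impossible since $c_1(M)\neq0$. So $\omega$ is a section of $\Omega^1_S\otimes M^{-j}$, and it vanishes. \hfill $\square$

\vspace{3mm}
The difference between the cohomology of $X$ and that of $Y$ will be expressed by the spaces
\[ R_E(F)=H^0(P_E,F)/H^0(P,F),\qquad R_H(F)=H^1(P_H,F). \]
We compute the second with the Stein covering of $P_H$ by $\{x_1\neq0\}$ and $\{x_2\neq0\}$. Both are spaces of Laurent series, in the monomials $x^\alpha$ if $F=\OO$ and $x^\alpha\pa_l$ if $F=\Theta$. The exponents are subject to
\begin{align*}
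&\alpha_1,\alpha_2\geq0,\quad\alpha_3\leq-1&&\mbox{for }R_E,\\
&\alpha_1,\alpha_2\leq-1,\quad\alpha_3\geq0&&\mbox{for }R_H.
\end{align*}
Holomorphic functions and differential operators on $P$ act in the usual way, followed by the omission of all other monomials.

\begin{Lemma}\label{tail}
Fix $j\in\Z$, and let $\ve$ be sufficiently small.
\begin{enumerate}
\item $L_\xi-2\pi ij$ is bijective on $R_E(\OO)$ and on $R_H(\OO)$.
\item It is bijective on $R_E(\Theta)$ if $j\geq1$, and on $R_H(\Theta)$ if $j\geq2$.
\item If $j=1$, its kernel on $R_H(\Theta)$ contains a series $\eta$ in which the monomial $\eta_0=x_1^{-n-1}x_2^{-1}\pa_3$ has coefficient $1$.
\end{enumerate}
\end{Lemma}

{\em Proof}. Write $L_\xi-2\pi ij=L'+L''$, where $L''$ is the Lie derivative along the nonlinear part of $\xi$. Put $k=\alpha$ for the monomial $x^\alpha$, and $k=\alpha-e_l$ for $x^\alpha\pa_l$, where $e_l$ is the $l$th unit vector. Then $L'$ multiplies the monomial by $k\cdot\mu-2\pi ij$. By (\ref{mu}) and the independence of $\mu_1$ and $\mu_3$ over $\R$, this number vanishes if and only if
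\begin{equation}\label{res}
k_1=k_2-jn,\qquad 12k_3=k_2-11j .
\end{equation}
We call such a monomial resonant.

If $F=\OO$, the real part of $k\cdot\mu$ is negative in $R_E$ and positive in $R_H$, so there is no resonance. Let $F=\Theta$ and $j\geq1$. In $R_E$ we have $k_1\geq-1$ and $k_3\leq-1$, whereas (\ref{res}) gives $12k_3=k_1+j(n-11)\geq0$. So again there is none. In $R_H$ we have $k_2\leq-1$ and $k_3\geq-1$. Then (\ref{res}) forces $j=1$ and $k=(-n-1,-1,-1)$. Thus $\eta_0$ is the only resonant monomial.

The signs of the ${\rm Re}\,\mu_l$ show that $|{\rm Re}\,k\cdot\mu|$ grows linearly with $|\alpha|=\sum|\alpha_l|$ in both $R_E$ and $R_H$. Hence there is $c>0$ such that, in the cases considered, all nonresonant monomials satisfy
\begin{equation}\label{low}
|k\cdot\mu-2\pi ij|\geq c(1+|\alpha|).
\end{equation}

For radii $r=(r_1,r_2,r_3)$ with $r_1=r_2$ and $0<r_l<\ve$, consider the weighted $\ell^1$ norm in which $x^\alpha$, or $x^\alpha\pa_l$, has norm $r^k$. Our spaces consist exactly of the series for which all these norms are finite. Let $\sum\xi''_l\pa_l$ be the nonlinear part of $\xi$, and let ${\mathfrak m}$ be the maximal ideal at $0$. By the tangency in Lemma \ref{real} we have $\xi''_1,\xi''_2\in(x_1,x_2){\mathfrak m}$ and $\xi_3''\in x_3{\mathfrak m}$. Therefore
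\[ \|\xi''_l\|\leq c'\ve r_l,\qquad r_m\|\pa_m\xi''_l\|\leq c'\ve r_l, \]
with $c'$ independent of $r$ and $\ve$. It follows that $\|L''v\|\leq c''\ve(1+|\alpha|)\|v\|$ for each monomial $v$. By (\ref{low}), if $\ve$ is small, $L''L'^{-1}$ has norm at most $1/2$ on the nonresonant series, in all the norms at once. The Neumann series now gives (1) and (2).

For (3), let $R'\subset R_H(\Theta)$ consist of the series all of whose monomials have total degree $\alpha_1+\alpha_2+\alpha_3$ greater than that of $\eta_0$. Since $L''$ raises the total degree, it preserves $R'$, and $L''\eta_0\in R'$. As above $L'+L''$ is bijective on $R'$. So we can take $\eta=\eta_0-(L'+L'')^{-1}L''\eta_0$. \hfill $\square$

\begin{Proposition}\label{cohX}
The following hold on $X$.
\begin{enumerate}
\item $H^1(X,\OO)$ has dimension one and weight zero, and $H^q(X,\OO)=0$ for $q\geq2$.
\item $H^2(X,\Theta)_j=0$ for all $j\geq2$.
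\item There is a class in $H^1(X,\Theta)_1$ whose pull-back by $\iota:P_H\ra X$ is the element $\eta$ of Lemma \ref{tail}.
\item Let $L$ be a line bundle on $X$. Then $H^0(X,\Omega^1\otimes L)=0$. If $L$ or $\Theta\otimes L$ has a nonzero section, then $L\cong\OO(mH)$ with $m\geq0$. Up to a constant, the section is then $e_m$ or $\xi\otimes e_m$ respectively, where $e_m$ is the canonical section of $\OO(mH)$.
\end{enumerate}
\end{Proposition}

{\em Proof}. We compare both $X$ and $Y$ with a complex built from the full polydisc $P$, much as one compares two quotients in geometric invariant theory (cf.\ \cite{te}).

Fix $F$ and $j$, and take $\ve$ as in Lemma \ref{tail}. For an open set $V\subset P$ let $A(V)$ be the Dolbeault complex of $F$. Let ${\mathcal B}(V)$ be the total complex of
\[ L_{\xi+\bar\xi}-2\pi ij:A(V)\ra A(V), \]
with the source in its usual degrees. On Dolbeault cohomology this map induces $L_\xi-2\pi ij$. For $V=P_E,P_H,P_*$ it is surjective, by integration along the trajectories. Its kernel is $A_j(N_E),A_j(N_H),A_j(N_*)$ respectively. So $\iota^*$ is a quasi-isomorphism from these three complexes to the corresponding ${\mathcal B}(V)$.

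For $V=P,P_E,P_H$ let ${\mathcal C}(V)$ be the total complex of
\[ A_j(U)\oplus{\mathcal B}(V)\ra{\mathcal B}(P_*),\qquad(a,b)\mapsto\iota^*a-b|_{P_*} . \]
The Mayer--Vietoris sequences of $Y=U\cup N_E$ and $X=U\cup N_H$ give
\[ H^q({\mathcal C}(P_E))=H^q(Y,F)_j,\qquad H^q({\mathcal C}(P_H))=H^q(X,F)_j . \]
The cone of the restriction ${\mathcal C}(P)\ra{\mathcal C}(V)$ is quasi-isomorphic to that of ${\mathcal B}(P)\ra{\mathcal B}(V)$. Since $P$ and $P_E$ are Stein, the cone of $A(P)\ra A(P_E)$ has only the cohomology $R_E(F)$, in degree $0$. By Hartogs' theorem and the covering by two Stein sets, the cone of $A(P)\ra A(P_H)$ has only the cohomology $R_H(F)$, in degree $1$.

Suppose that $F=\OO$, or that $F=\Theta$ and $j\geq1$. Then ${\mathcal C}(P)\ra{\mathcal C}(P_E)$ is a quasi-isomorphism by Lemma \ref{tail}. We obtain an exact sequence
\begin{equation}\label{les}
\cdots\ra H^q(Y,F)_j\ra H^q(X,F)_j\ra W^q\ra H^{q+1}(Y,F)_j\ra\cdots .
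\end{equation}
Here $W^1$ and $W^2$ are the kernel and cokernel of $L_\xi-2\pi ij$ on $R_H(F)$, and $W^q=0$ for other $q$. By construction the first map commutes with restriction to $U$, and $H^1(X,F)_j\ra W^1\subset H^1(P_H,F)$ is the pull-back by $\iota$. Now (1), (2) and (3) follow from (\ref{les}) and Lemmas \ref{cohY} and \ref{tail}.

By Lemma \ref{sphere}, ${\rm Pic}\,X=H^1(X,\OO)$. This space is isomorphic to $H^1(Y,\OO)$ compatibly with restriction to $U$. Hence $L|U\cong I_\chi|U$ for some $\chi$. Sections over $U$ extend to $Y$, because $E$ has codimension two. By Lemma \ref{sec}, $\Omega^1\otimes L$ has no nonzero section, and a nonzero section of $L$ vanishes nowhere on $U$. Likewise a nonzero section of $\Theta\otimes L$ has the form $\xi\otimes e$ on $U$, where $e$ is a nowhere vanishing section of $L|U$. Since $\xi$ has no zero on $H$, the section $e$ extends holomorphically to $X$. This proves (4). \hfill $\square$

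\section{Proof of main results}

{\em Proof of Theorem \ref{main} and Proposition \ref{fam}}. We take $X_0=X$. By Proposition \ref{cohX}(4), $H$ is its only irreducible hypersurface.

We first construct the family. Choose an $S^1$-invariant Hermitian metric on $X$, and let ${\bf G}$ be the Green operator on $\Theta$-valued forms. Let $\omega_1$ be the harmonic representative of the class in Proposition \ref{cohX}(3). Following Kuranishi \cite{ku} we put
\[ \omega(t)=\sum_{k\geq1}\omega_kt^k,\qquad\omega_k=\frac12\,\bar\pa^*{\bf G}\sum_{a+b=k}[\omega_a,\omega_b]\quad(k\geq2). \]
The series converges for small $t$. It defines a holomorphic family of complex structures provided that the harmonic part of $[\omega(t),\omega(t)]$ vanishes. By induction $\omega_k$ has weight $k$. So the coefficient of $t^k$ in that harmonic part lies in $H^2(X,\Theta)_k$ with $k\geq2$, and it is zero by Proposition \ref{cohX}(2).

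We thus obtain a family $f:{\mathcal X}\ra T$ over a disc, whose Kodaira--Spencer class is that of $\omega_1$ up to sign. Its fibers are diffeomorphic to $S^6$ by Lemma \ref{sphere}. Since $\vp_s^*\omega(t)=\omega(e^{2\pi is}t)$, the action of $S^1$ on $X$ extends to a holomorphic action on ${\mathcal X}$ which rotates $T$.

Next we extend line bundles. Shrink $T$ so that $H^q(X_t,\OO)=0$ for $q\geq2$ and all $t$. By the constancy of the Euler characteristic, $h^1(X_t,\OO)=1$. Hence $R^1f_*\OO$ is free of rank one and commutes with base change. Average a generator over $S^1$. This does not change its value at $0$, because $H^1(X,\OO)$ has weight zero. After shrinking $T$ again we have an invariant class $\zeta\in H^1({\mathcal X},\OO)$ which generates $H^1(X_t,\OO)={\rm Pic}\,X_t$ for every $t$. So every line bundle on every $X_t$ is the restriction of one of the bundles ${\mathcal L}_c=\exp(c\zeta)$, $c\in\C$. The isomorphism class of ${\mathcal L}_c$ is $S^1$-invariant. If $c\neq0$, its restriction to each fiber is nontrivial.

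\vspace{2mm}
{\bf Claim}. Let $t\neq0$. Then $H^0(X_t,{\mathcal L}_c)=0$ for $c\neq0$, and for all $c$
\[ H^0(X_t,\Theta\otimes{\mathcal L}_c)=H^0(X_t,\Omega^1\otimes{\mathcal L}_c)=0 . \]

\vspace{2mm}
Let ${\mathcal V}$ be the corresponding bundle ${\mathcal L}_c$, $\Theta_{{\mathcal X}/T}\otimes{\mathcal L}_c$ or $\Omega^1_{{\mathcal X}/T}\otimes{\mathcal L}_c$. The set of $t$ with $H^0(X_t,{\mathcal V})\neq0$ is analytic and invariant under rotations. Suppose that it contains a point $t\neq0$. Then it is all of $T$, so $f_*{\mathcal V}\neq0$ and ${\mathcal V}$ has a nonzero section on ${\mathcal X}$. After division by a power of $t$, this section has nonzero restriction to $X$. By Proposition \ref{cohX}(4) the case of $1$-forms does not occur. In the other two cases we may assume that the restriction is $e_m$ with $m\geq1$, or $\xi\otimes e_m$ with $m\geq0$. We show that neither extends even to first order in $t$.

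Pull the family modulo $t^2$ back to $P_H$ by the local biholomorphism $\iota$. It becomes trivial on the Stein sets $\{x_1\neq0\}$ and $\{x_2\neq0\}$, and so does ${\mathcal L}_c$. The gluing of the family is given by $\pm\eta\in R_H(\Theta)$, and that of the line bundle by some $a\in R_H(\OO)$. The section $e_m$ becomes $x_3^m$. Changing the sign of $a$ if necessary, we can write the condition for a first order extension as
\begin{align}
\eta(x_3^m)+ax_3^m&=0\quad\mbox{in }R_H(\OO),\label{o1}\\
[\eta,x_3^m\xi]+ax_3^m\xi&=0\quad\mbox{in }R_H(\Theta),\label{o2}
\end{align}
respectively. Write $\eta=\sum\eta_l\pa_l$ and $\xi=\sum\xi_l\pa_l$, with $l=1,2,3$. Multiplication by $x_3$ is injective on $R_H(\OO)$. By Lemma \ref{tail}(3), $x_1\eta_3$ contains the monomial $x_1^{-n}x_2^{-1}$. Hence
\begin{equation}\label{key}
\mbox{neither $\eta_3$ nor $x_1\eta_3$ belongs to $x_3R_H(\OO)$.}
\end{equation}

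Equation (\ref{o1}) gives $m\eta_3=-x_3a$, which contradicts (\ref{key}) since $m\geq1$.

Since $[\xi,\eta]=2\pi i\eta$, equation (\ref{o2}) gives $x_3^m\eta=b\,\xi$ for some $b\in R_H(\OO)$. Thus $x_3^m\eta_l=b\,\xi_l$ for each $l$. Eliminating $b$ and cancelling $x_3^m$, we get
\[ \xi_l\eta_3=\xi_3\eta_l\in x_3R_H(\OO),\qquad l=1,2. \]
On a small polydisc $\xi_1$ and $\xi_2$ generate the ideal $(x_1,x_2)$. Therefore $x_1\eta_3\in x_3R_H(\OO)$, again contradicting (\ref{key}). The Claim is proved.

Now let $t\neq0$. A compact hypersurface in $X_t$ would give a nontrivial line bundle with a nonzero section. A subsheaf of rank one of $\Theta$ would give a nonzero map from a line bundle, namely its reflexive hull, to $\Theta$. The annihilator of a subsheaf of rank two would give a nonzero map from a line bundle to $\Omega^1$. All three are excluded by the Claim. \hfill $\square$

\vspace{3mm}
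{\em Proof of Corollary \ref{cor}}. A nonconstant meromorphic function has a polar hypersurface, so there is none. A nonzero pluricanonical form would vanish nowhere. Since the Picard group is a vector space, the canonical bundle would then be trivial. A nonzero holomorphic $3$-form has a nonzero class in $H^3(S^6,\C)$, which is absurd. A vector field, foliation or distribution defines a subsheaf of $\Theta$ of rank one or two. As there is no such subsheaf, none of these exists, and $\Theta$ is stable for every Gauduchon metric. The Hermite--Einstein metric is then provided by the theorem of Li and Yau \cite{ly}. \hfill $\square$

\vspace{3mm}
{\em Remark 5.1}. The threefolds $X_t$ still contain curves for small $t$. From $g^*M=M+C$ and $(g^*M)^2=M^2$ we get $M\cdot C=1$ and $M\cdot g(C)=-1$. So the rational curve $D$ has normal bundle $\OO(-1)\oplus\OO(-1)$, and it survives in every small deformation of $X$. We do not know whether $S^6$ has a complex structure without curves, the case considered in \cite{pe}.

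\end{document}
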